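# Fully dynamic data structures for first-order logic with connectivity under vertex failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Separator logic adds to first-order logic atoms saying that two vertices stay connected after some given vertices fail. Pilipczuk, Schirrmacher, Siebertz, Toruńczyk and Vigny proved that its model-checking problem is fixed-parameter tractable on graphs excluding a topological minor, and essentially on no other subgraph-closed classes. We prove that on the same graphs every formula of separator logic can be maintained under edge insertions and deletions, deterministically and in polylogarithmic amortized time. The data structure also finds and lists answers to formulas with free variables.

We do not maintain a tree decomposition. Instead we keep one representative of every logical type over the recently updated vertices, at logarithmically many time scales. We prove that the number of these types is linear, and we compute them exactly. Exactness prevents the overheads of the time scales from multiplying.

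## 1 Introduction

### 1.1 Connectivity under vertex failures

*Separator logic*, introduced by Bojańczyk [Boj21] and by Schirrmacher, Siebertz and Vigny [SSV21], extends first-order logic (FO) on vertex-colored graphs by atoms $\mathsf{conn}_k(u,v,z_1,\dots,z_k)$. Such an atom holds if some $u$–$v$ path avoids $z_1,\dots,z_k$. For each fixed $k$, the logic expresses $k$-vertex-connectivity, the existence of a feedback vertex set of size $k$, and elimination distance at most $k$ to an FO-definable class.

Pilipczuk et al. [PSSTV22] proved that on graphs excluding a topological minor, queries of this logic can be answered in constant time after cubic preprocessing. Later work improved their connectivity oracle [LLPSW26] and extended their meta theorem to stronger logics [SSSTV24, SSSSTV26]. These results concern a fixed graph, and they are built on its decomposition into unbreakable bags. A single new edge can merge a long chain of such bags, so the decomposition is difficult to maintain when the graph changes.

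For changing graphs, individual properties have been studied one at a time. Connectivity, 2-edge-connectivity and biconnectivity admit polylogarithmic amortized update time [HLT01], and $k$-edge-connectivity admits update time $n^{o(1)}$ [JS21]. See [MPY26] for a recent account.

### 1.2 Dynamic meta theorems

Fully dynamic meta theorems are known for FO on graphs of bounded degree [BKS18] and for monadic second-order logic (MSO) on graphs of bounded treewidth [KMNPS23, Kor25]. Dvořák and Tůma [DT13] maintained subgraph counts on classes of bounded expansion, and asked whether all of FO can be maintained. Bosek, Nadara, Pilipczuk and Zych-Pawlewicz [BNPZ26] report that there had been no progress on this question since. They give randomized data structures for two further properties, distance-$r$ domination and independence.

Our main result answers the question on all classes excluding a topological minor, and does so for the whole of separator logic. An *update* inserts an edge, deletes an edge, or changes the colors of a vertex.

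**Theorem 1.1.** *For every formula $\varphi(\bar x,\bar y)$ of separator logic there are a constant $c$ and a deterministic data structure that maintains an $n$-vertex colored graph $G$ under updates and answers the following query: given $\bar a$, output some $\bar b$ with $G\models\varphi(\bar a,\bar b)$, or report that there is none. If $G$ excludes $K_t$ as a topological minor at all times, then the initialization and any $p$ operations take time $O_{\varphi,t}((n+p)\log^c n)$.*

The data structure does not need to know $t$. Its answers are correct on all graphs, and the exponent $c$ depends on $\varphi$ only. Answers can also be listed.

**Theorem 1.2.** *In the setting of Theorem 1.1, one can also list all $N$ tuples $\bar b$ with $G\models\varphi(\bar a,\bar b)$ in amortized time $O_{\varphi,t}((N+1)\log^c n)$.*

The assumption on $G$ is essentially necessary. On a subgraph-closed class in which a subdivision of any given graph can be found in polynomial time, model checking separator logic is $\mathsf{AW}[\star]$-hard [PSSTV22]. The bound of Theorem 1.1 on such a class would put $\mathsf{AW}[\star]$ in non-uniform $\mathsf{FPT}$. So the dynamic and static frontiers of tractability coincide. Also, $\Omega(\log n)$ time per operation is needed already for connectivity in unions of paths [PD06].

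On arbitrary graphs we can handle edge failures. *Edge-failure logic* is first-order logic with variables for vertices and for edges. Its atoms are equalities, colors, and the statements "$u$ and $v$ are connected in $G-\{e_1,\dots,e_k\}$". It has no adjacency or incidence atom. It can say, for instance, that deleting some $k$ edges leaves red vertices in at least $r$ components.

**Theorem 1.3.** *For a formula of edge-failure logic, the operations of Theorem 1.1 can be supported on all graphs. Starting from $n$ vertices and $m$ edges, $p$ operations take time $O_\varphi((n+m+p)\log^c n)$.*

**Organization.** Section 2 outlines the proof and Section 3 collects tools. Section 4 defines types and bounds their number. Sections 5–7 develop three components of the data structure, and Section 8 assembles them. Section 9 proves Theorems 1.2 and 1.3.

## 2 Overview

**Representatives.** Suppose $\varphi$ is a sentence with $q$ quantifiers, and let $A_q$ contain the recently updated vertices. Choose a set $A_{q-1}$ with one vertex of each type over $A_q$, then a set $A_{q-2}$ with one vertex of each type over $A_{q-1}$, and so on. As in the Tarski–Vaught test, the $i$th quantifier of $\varphi$ may be restricted to $A_{q-i}$. The rest of the graph matters only for connectivity and can be contracted. We call the result a *view*. Our combinatorial result, Theorem 4.5, implies that the view has size $O(|A_q|+1)$.

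**Levels.** Level $j$ is rebuilt every $2^j$ operations, and its view is computed from the view of level $j+1$. Hierarchies of this kind are standard; see [JS21, MPY26]. Their usual weakness is that one change at a level causes several changes at the next, and these factors multiply.

We avoid this by using the true types in $G$, which do not depend on the view in which they are computed. True types only refine as $A_q$ grows. Hence no representative is withdrawn between rebuildings, and the number of changes at a level is controlled by its own size.

**Computing types.** Following [PSSTV22], we use unbreakability to make connectivity local. Section 6 adds a few vertices to $A_q$ so that the remaining components are unbreakable. It combines the set families of randomized contractions [CCHPP16] with greedy tree packings [TK00, Tho07].

Gaifman's theorem would now give a sufficient condition for two vertices to have the same type. That is not enough, because the condition has higher quantifier rank than the view preserves. Section 7 gives a local procedure that compares types exactly, without increasing the rank.

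## 3 Preliminaries

Fix $\varphi(\bar x,\bar y)$, and let $q\ge2$ be at least $|\bar x|+|\bar y|$ plus the quantifier rank of $\varphi$. The number of colors is constant. Constants in $O(\cdot)$ may depend on $\varphi$ and $t$. The notation $\tilde O(\cdot)$ also hides a power of $\log n$ whose exponent depends only on $q$.

### 3.1 Graphs

We write $V=V(G)$, and $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$. The *size* of a graph is its number of vertices plus edges. We call a graph *$t$-free* if it has no $K_t$ topological minor. There is $\delta=\delta(t)$ such that a $t$-free graph on $N$ vertices has at most $\delta N$ edges [Mad67]. In particular, $t$-free graphs form a class of bounded expansion.

The *$r$-projection* of $u\notin B$ onto $B$ is the set of vertices of $B$ reachable from $u$ by a path of length at most $r$ with no other vertex in $B$.

**Theorem 3.1** ([DDF+16]). *For every class of bounded expansion and every $r$ there is a constant $\kappa$ with the following property. In a graph of the class, every nonempty set $B$ has a superset $B'$ with $|B'|\le\kappa|B|$ such that the $r$-projections onto $B'$ have size at most $\kappa$ and take at most $\kappa|B|$ values.*

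**Theorem 3.2** ([HLT01]). *Starting from an edgeless graph, one can maintain the connected components and a minimum spanning forest deterministically, in polylogarithmic amortized time per edge insertion or deletion.*

The underlying dynamic trees also provide the total vertex weight of each component. New vertices are handled by rebuilding whenever their number doubles.

### 3.2 Logic

**Replacement.** We use the standard composition property of MSO. For all $\rho,k$ there is $f(\rho,k)$ as follows. In a colored graph with any number of constants, a set $X$ that contains no constant and has $|N(X)|\le k$ can be replaced by at most $f(\rho,k)$ vertices without changing the true MSO sentences of rank $\rho$. Indeed, graphs with $k$ boundary vertices have finitely many rank-$\rho$ theories, and gluing respects them.

**First-order types.** The next lemma is a variant of a result of [PST18]. Here a single formula may use all the constants.

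**Lemma 3.3.** *Fix $\rho$. Let $J$ be a $t$-free colored graph and $B\subseteq V(J)$ be nonempty. The FO formulas of rank $\rho$ with constants from $B$ divide $V(J)$ into $O_\rho(|B|)$ classes.*

*Proof.* We need Gaifman locality [Gai82] with bounds independent of the number of unary predicates, so we recall its proof. The claim is that for all $\rho,\ell$ there are $r,\rho^*$ such that two $\ell$-tuples $\bar a,\bar b$ in the same colored graph are $\rho$-equivalent whenever their $r$-balls are $\rho^*$-equivalent.

This is clear for $\rho=0$. Let $r_0,\rho_0$ work for $(\rho-1,\ell+1)$. Put $\lambda=2r_0+1$ and $r=3\lambda+r_0$, and take $\rho^*$ large in terms of $\rho_0,\ell,\lambda$. A move $c$ within distance $3\lambda$ of $\bar a$ is answered using the equivalence of the balls.

For any other move $c$, call a vertex *good* if its $r_0$-ball is $\rho_0$-equivalent to that of $c$. Any good vertex at distance more than $\lambda$ from $\bar b$ is a valid answer. Suppose there is none. Then a largest set of good vertices at pairwise distance more than $2\lambda$ has at most $\ell$ members, all within distance $\lambda$ of $\bar b$. An equally large such set lies within distance $\lambda$ of $\bar a$. Adding $c$ to it contradicts maximality. This proves the claim.

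Now take $B'$ from Theorem 3.1 for radius $r+1$. Replace $J$ by $J-B'$, with one unary predicate for the neighborhood of each vertex of $B'$. Formulas translate without increasing their rank. The $r$-ball of a vertex uses only the predicates from its $(r+1)$-projection. So each of the $O_\rho(|B|)$ projections accounts for boundedly many classes, and $B'$ for at most $|B'|$ more. ∎

## 4 Types over a set of terminals

### 4.1 Types and chains

Let $U\subseteq V$ and let $\bar x$ be a possibly empty tuple over $U$. The *atomic type* $\mathrm{tp}^0_U(\bar x)$ records:

1. the colors of the entries, and the equalities and adjacencies between them;
2. the neighbors outside $U$ of each entry;
3. the set of all neighborhoods $N(D)$ of components $D$ of $G[U-\bar x]$.

Entries are referred to by their positions, and vertices outside $U$ by their names. Put
$$\mathrm{tp}^{i+1}_U(\bar x)=\big(\mathrm{tp}^i_U(\bar x),\ \{\mathrm{tp}^i_U(\bar xy):y\in U\}\big).\tag{1}$$

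As usual, two types of rank $m$ are equal exactly when Duplicator can preserve atomic types for $m$ rounds. The type of a tuple determines the types of its reordered subtuples, because the atomic type shows how components merge when an entry is dropped. For a given rank and length, the number of types is bounded in terms of $|N(U)|$. Finally, $\mathrm{tp}^m_V(\bar x)$ determines which separator logic formulas of rank $m$ hold for $\bar x$.

Let $A\subseteq V$ be a set of *terminals*. The *cells* of $A$ are the components of $G-A$. A cell $C$ is *narrow* if $|N(C)|\le\omega$ and *wide* otherwise. The threshold $\omega$ is fixed in Section 6.

Define an equivalence $\sim^m_A$ on $V$ as follows. Each terminal is alone in its class. For $u,v$ in cells $C,C'$, we put $u\sim^m_Av$ if $\mathrm{tp}^m_C(u)=\mathrm{tp}^m_{C'}(v)$ and, in addition, $C=C'$ or both cells are narrow. Equality of the types implies $N(C)=N(C')$. Note that $\sim^m_A$ does not depend on the edges and colors inside $A$.

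**Lemma 4.1.** *Let $u\sim^m_Av$ lie in cells $C,C'$. Then $\mathrm{tp}^m_U(\bar xu)=\mathrm{tp}^m_U(\bar xv)$ for every $U\supseteq C\cup C'$ and every tuple $\bar x$ over $U\cap A$.*

*Proof.* Duplicator copies moves outside $C\cup C'$. She plays $C$ on the left against $C'$ on the right, starting from $(u,v)$. If $C\ne C'$, she also plays $C'$ on the left against $C$ on the right, starting from empty tuples.

The final tuples agree in items 1 and 2. After deleting them from $U$, the parts outside $C\cup C'$ are identical, and the components inside $C\cup C'$ have the same set of neighborhoods. These data determine item 3. ∎

**Lemma 4.2.** *If $A\subseteq A'$, then $\sim^m_{A'}$ refines $\sim^m_A$.*

*Proof.* Let $u\sim^m_{A'}v$ lie in cells $C,C'$ of $A'$. If $N(C)\subseteq A$, these are also cells of $A$. Otherwise both lie in one cell $U$ of $A$, and Lemma 4.1 applies. ∎

A *chain* is a sequence $A_q\subseteq A_{q-1}\subseteq\dots\subseteq A_0\subseteq V$. It is *complete* if $A_m$ meets every class of $\sim^m_{A_{m+1}}$, for all $m<q$. *Restricted types* are defined by (1) with $y$ ranging over $U\cap A_i$.

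**Lemma 4.3.** *Consider a complete chain, $m\le q$, and a tuple $\bar x$ over $U\cap A_m$. Suppose that $U=V$, or that $U$ is connected, $N(U)\subseteq A_m$ and $\bar x$ is nonempty. Then the restricted type of $\bar x$ of rank $m$ equals $\mathrm{tp}^m_U(\bar x)$.*

*Proof.* By induction on $m$, it suffices to find for each $y\in U$ some $y'\in U\cap A_{m-1}$ with $\mathrm{tp}^{m-1}_U(\bar xy)=\mathrm{tp}^{m-1}_U(\bar xy')$. Take $y'\in A_{m-1}$ with $y'\sim^{m-1}_{A_m}y$. If $y'\ne y$, let $C\ni y$ and $C'\ni y'$ be their cells. Then $C\subseteq U$. If $U\ne V$, then $C$ has a neighbor in $U$, because $U$ is connected and meets $A_m$. Hence $C'\subseteq U$ as well. Apply Lemma 4.1. ∎

### 4.2 The number of types

**Lemma 4.4.** *Let $G$ be $t$-free. The cells of $A$ have $O(|A|+1)$ distinct neighborhoods. The sum of $|N(C)|$ over the cells with $|N(C)|\ge t$ is at most $c_0|A|$, for a constant $c_0=c_0(t)$.*

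*Proof.* Take any family of disjoint connected subsets of $V-A$. Start with the edgeless graph on $A$ and go through the sets. Whenever a set has two neighbors in $A$ that are not yet joined, use it to join one such pair. The result is a topological minor of $G$. It has at most $\delta|A|$ edges and no $K_t$, and it has $O(|A|+1)$ cliques because it is $2\delta$-degenerate. The neighbors in $A$ of each unused set form a clique. This proves the first assertion. It also shows that at most $\delta|A|$ sets of the family have $t$ or more neighbors in $A$.

For each cell with $|N(C)|\ge t$, take a rooted spanning tree and attach each terminal of $N(C)$ to it by one edge. Repeatedly cut off the subtree at a lowest vertex with at least $t$ terminals below it. Over all cells, at most $\delta|A|$ subtrees are cut off, and at most $t\delta|A|$ attachments are left over.

If a cut-off subtree has $p$ terminals, its root has at least $p/t$ internally disjoint paths to distinct terminals. All these paths form a topological minor on at most $(1+\delta)|A|$ vertices. Hence the numbers $p$ sum to at most $t\delta(1+\delta)|A|$. ∎

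**Theorem 4.5.** *If $G$ is $t$-free, $\omega\ge t$ and $m<q$, then $\sim^m_A$ has $O(|A|+1)$ classes.*

The proof first makes the cells unbreakable, and then shrinks the small sides as in recursive understanding [CCHPP16, LRSZ18]. Both steps are used only in the analysis.

*Proof.* Let $w\ge\max(t,2c_0q)$ be a constant. Suppose some cell $C$ contains a set $S$ of at most $q$ vertices such that two components of $C-S$ each have at least $w$ terminal neighbors. Make the vertices of $S$ terminals, and repeat. Each step increases the number of cells with at least $w$ neighbors. After $i$ steps, Lemma 4.4 gives $iw\le c_0(|A|+qi)$, so $qi\le|A|$. By Lemma 4.2 we may therefore assume that no step applies.

Cells with fewer than $t$ neighbors are narrow. They contribute boundedly many classes for each of $O(|A|+1)$ neighborhoods. So consider a cell $C$ whose neighborhood $B$ has at least $t$ vertices, and a set $R\subseteq C$ of vertices with distinct types $\mathrm{tp}^m_C$. By Lemma 4.4 it suffices to prove $|R|=O(|B|)$.

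The graph $J=G[C\cup B]$ has the following properties, where $U=V(J)-B$.

* (a) $J$ is $t$-free.
* (b) The vertices of $R$ have distinct types $\mathrm{tp}^m_U$.
* (c) For each $S\subseteq U$ with $|S|\le q$, at most one component of $J[U-S]$ has $w$ or more neighbors in $B$.

With constants for $B\cup R$, these properties are expressible in MSO with a rank $\rho$ that does not depend on $|B|$ or $|R|$. Replace $J$ by a colored graph with the same rank-$\rho$ theory and as few vertices as possible. Properties (a)–(c) persist.

Let $|S|\le q$, and let $D$ be a component of $J[U-S]$ with fewer than $w$ neighbors in $B$. Since $|N(D)|<w+q$, there are boundedly many types $\mathrm{tp}^m_D$. Lemma 4.1, with terminals $B\cup S$, and (b) give $|D\cap R|=O(1)$. So $D-R$ contains no constant and has boundedly many neighbors. By replacement and the minimality of $J$, we get $|D|\le c_1$ for a constant $c_1$.

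By (c), $J[U-S]$ therefore has at most one component with more than $c_1$ vertices. Two vertices are connected in $J[U-S]$ exactly when they lie in a common connected set of at most $c_1$ vertices, or each lies in a connected set of $c_1+1$ vertices. This is a first-order condition. Consequently each type $\mathrm{tp}^m_U$ of a vertex is defined by an FO formula of bounded rank with constants from $B$. Lemma 3.3 gives $|R|=O(|B|)$. ∎

## 5 Views

A *block* of a set $W\subseteq V$ is the union of all cells of $W$ with a given neighborhood. The *view* $H(W)$ is the simple graph obtained from $G$ by turning each block into one vertex. The vertices of $W$ are called *real*. The *weight* of a vertex of the view is the number of vertices of $G$ it represents. By Lemma 4.4, $H(W)$ has size $O(|W|+1)$ when $G$ is $t$-free.

For $A\subseteq W$, let $\Gamma=\Gamma(W,A)$ be the graph $H(W)-A$, with a loop at $x$ for each edge from $x$ to $A$. Each component of $\Gamma$ is either a single block, or contains a real vertex and represents exactly one cell of $A$. In the second case we use the same name for the component and the cell.

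A *phase* for $(W,A)$ is a period in which $A\subseteq W$ only grow and all updates of $G$ take place inside $A$. Let $M$ be the current size of $H(W)$ plus the number of updates so far in the phase. This number never decreases.

Adding a vertex $z$ to $W$ only splits the block containing $z$, because the new cells are exactly those adjacent to $z$. By convention, a heaviest resulting block keeps the old vertex of the view. The other blocks and $z$ become new vertices.

**Lemma 5.1.** *During a phase, $H(W)$ undergoes $O(M\log n)$ insertions and deletions of vertices and edges. The same holds for $H(A)$.*

*Proof.* The view vertex representing a given vertex of $G$ changes at most $\log n+1$ times, since each time its weight at least halves or it becomes real. Every inserted edge of the view is witnessed by an edge of $G$. Charge it to the edge of the final view that represents this witness, or to the update that deleted the witness. Each of these is charged $O(\log n)$ times. Vertices are charged in the same way. Deletions are bounded by insertions plus the initial size. Finally, $H(A)$ is a quotient of $H(W)$, so it is no larger. ∎

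The *record* of a component $C$ of $\Gamma$ stores its vertices, the set $N(C)\subseteq A$, and the list of neighbors in $C$ of each terminal of $N(C)$.

**Lemma 5.2.** *Consider a phase starting with $A=\emptyset$. Given the changes of $H(W)$, one can maintain $\Gamma$, the records and $H(A)$ in total time $\tilde O(M)$.*

*Proof.* Apply Theorem 3.2 to $\Gamma$. Adding a vertex to $W$ or to $A$ splits at most one component and merges none. A heaviest resulting component keeps the record. We traverse the others and give them new records. A vertex or edge is traversed only when the weight of its component halves. By Lemma 5.1 the total cost is $\tilde O(M)$.

The records within one block of $A$ share a pointer to its vertex in $H(A)$. Suppose $z$ is added to $A$, and let $C\subseteq X$ be its cell and block. The new blocks are $X-C$, if nonempty, and the components of $C-z$ grouped by neighborhood. All but one of these components have been traversed, so we can group them by sorting and membership tests.

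The edges at new vertices of $H(A)$ are read from the records or from the old vertex. It remains to delete the edges lost by the block that keeps the old vertex.

* If this block is $X-C$, there are none.
* If it contains the heaviest component, each lost terminal is adjacent to $z$ or to a traversed component.
* Otherwise we scan $N(C)$. Each scanned terminal is lost or is adjacent to a traversed component.

So the work is bounded by the traversals, the degree of $z$ and the changes of $H(A)$, up to logarithmic factors. ∎

## 6 Keeping the cells unbreakable

Set $L=\lceil\log_2n\rceil$ and
$$\Delta=L^2,\quad h=2L+2,\quad \tau=q\Delta h,\quad \sigma=\tau\Delta,\quad s=\sigma+q\Delta,\quad \beta=q\Delta(s+1),\quad \omega=2\beta .$$
All these numbers are $\tilde O(1)$. The *volume* of a vertex set of $\Gamma$ is the number of edges incident with it, loops included. The pair $(W,A)$ is *unbreakable* if:

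* **(U1)** every real vertex of $\Gamma$ has degree at most $\Delta$ in $H(W)$;
* **(U2)** for every component $C$ of $\Gamma$ and every set $S$ of at most $q$ real vertices, at most one component of $C-S$ has volume at least $s$.

**Lemma 6.1.** *There is a data structure that runs along a phase in time $\tilde O(M)$, plus $\tilde O(1)$ per call. When called, it either certifies that $(W,A)$ is unbreakable, or returns a nonempty subset of $W-A$, called a request. If each request is added to $A$ before the next call, then at any moment the requests returned so far have total size at most $6M/\Delta$.*

*Proof.* A vertex violating (U1) is requested on its own. Each of its edges is later accounted for by a distinct edge of the view or by a deletion. So there are at most $2M/\Delta$ such requests. We turn to (U2).

**Free edges.** Give the vertices and edges of $\Gamma$ distinct identifiers of $O(\log n)$ bits. We use a family $\mathcal F$ of $\tilde O(1)$ sets of identifiers with the following property. For all disjoint $X,Y$ with $|X|\le q+2q^2$ and $|Y|\le3q\Delta(\sigma+1)$, some $F\in\mathcal F$ contains $X$ and avoids $Y$.

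To obtain $\mathcal F$, note that the differences between members of $X$ and members of $Y$ have $\tilde O(1)$ prime divisors in total. So for each of the first $\tilde O(1)$ primes, we take all unions of at most $q+2q^2$ residue classes.

We run the following construction for each $F\in\mathcal F$. An edge is *late* if it has an endpoint in $F$ but is not itself in $F$. Otherwise it is *early*. Order the edges with the early ones first, breaking ties by identifiers. Let $\Gamma_{<e}$ be the spanning subgraph formed by the edges before $e$. Call $e$ *free* if one of its endpoints lies in a component of $\Gamma_{<e}$ with fewer than $\sigma$ edges.

*Claim 1. Each component of the graph of free edges has at least $\sigma$ edges or spans a component of $\Gamma$. The free edges can be maintained in time $\tilde O(1)$ per change of $\Gamma$.*

Consider a component with fewer than $\sigma$ free edges. If some non-free edge were incident with it, the first such edge would be free by definition. This proves the first assertion.

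For a vertex $x$, let $\Phi(x)$ be the set of edges $e$ such that the component of $x$ in $\Gamma_{<e}$ is incident with $e$ and has fewer than $\sigma$ edges. Each such edge joins this component, so $|\Phi(x)|\le\sigma$. With sorted adjacency lists, we find $\Phi(x)$ in time $\tilde O(1)$ by growing the component until it has $\sigma$ edges. Inserting or deleting $xy$ changes the status of another edge only if that edge lies in $\Phi(x)\cup\Phi(y)$, computed without $xy$. This proves the claim.

**Forest packings.** Let $T_1,\dots,T_\tau$ be successive minimum spanning forests of $\Gamma$. For $T_i$, a free edge costs $-1$, and any other edge costs the number of earlier forests containing it. Ties are broken by identifiers. The *load* of an edge is the number of forests containing it.

We maintain the packing by the argument of Thorup and Karger [TK00]. Deleting an edge does not decrease the load of any other edge $f$ in $T_1,\dots,T_i$. Indeed, assume this for $i-1$. If the load of $f$ in the first $i-1$ forests has grown, we are done. Otherwise no new edge precedes $f$ in Kruskal's order, so $f$ stays in $T_i$ if it was there. The sum of all loads does not increase, so the loads in $T_1,\dots,T_i$ grow by at most $i$ in total.

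Insertion is the reverse operation, and a change of status is a deletion followed by an insertion. Each therefore causes $O(\tau^2)$ updates of the structures from Theorem 3.2.

*Claim 2. If (U1) holds and (U2) fails, then for some $F$ a non-free edge has load at least $h$.*

Let $D_1,D_2$ be components of $C-S$ of volume at least $s$. Each contains at least $\sigma$ edges. Let $B$ be the component of $C-D_1$ containing $D_2$, and let $Q$ be the set of edges leaving $B$. Each edge of $Q$ joins $D_1$ to $S$, so $1\le|Q|\le q\Delta$.

At every endpoint of an edge of $Q$, choose a connected set of $\sigma$ edges on the same side. For an endpoint in $D_1$, choose it inside $D_1$. For an endpoint in $S$, follow a path in $B$ towards $D_2$ and continue inside $D_2$. At most $2q^2$ chosen edges are incident with $S$.

Take $F$ containing $S$ and these edges, and avoiding $Q$ and all other vertices of the chosen sets. Then all chosen edges are early and all edges of $Q$ are late. So no edge of $Q$ is free. Every forest uses an edge of $Q$, so one of them has load at least $\tau/(q\Delta)=h$. This proves the claim.

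**Requests.** If (U1) holds and no packing has a non-free edge of load at least $h$, we certify unbreakability. Otherwise fix such a packing, and let $E_\ell$ be its set of non-free edges of load at least $\ell$. Since $|E_1|\le n^2$, there is $1\le\ell<h$ with $|E_\ell|\le2|E_{\ell+1}|$. Let $\gamma$ be the number of components of $\Gamma-E_\ell$ minus the number of components of $\Gamma$.

Each edge of $E_{\ell+1}$ entered some forest at cost $\ell$. At that point Kruskal's algorithm had scanned all edges outside $E_\ell$, and from then on it chooses at most $\gamma$ edges. Thus $0<|E_\ell|\le2\tau\gamma$. Blocks are pairwise non-adjacent, so each edge of $E_\ell$ has a real endpoint. We request one such endpoint per edge.

To bound the total, call a component of $\Gamma-E_\ell$ that is not a component of $\Gamma$ a *part*, and regard it as a subset of $V$. By Claim 1, it is incident with at least $\sigma$ edges of the view. This remains true later if deleted edges are counted.

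Once the request is added to $A$, every cell is contained in the part or disjoint from it. So the parts created during the phase form a laminar family. A cell that is split into $p$ parts increases the number of minimal parts by at least $p-1$. Minimal parts are disjoint, so there are at most $2M/\sigma$ of them. Hence the numbers $\gamma$ sum to at most $2M/\sigma$, and these requests have total size at most $4\tau M/\sigma=4M/\Delta$. ∎

## 7 Maintaining types exactly

### 7.1 Local systems

We first work in an abstract setting. Fix $m<q$. A *local system* consists of:

* finite sets $X_0\supseteq X_1\supseteq\dots\supseteq X_m$;
* a string, called the *code*, for each nonempty tuple over $X_0$ of length at most $q$;
* a reflexive and symmetric relation of being *near* on $X_0$.

Two tuples are *far* if no entry of one is near an entry of the other. We require that a code, and the list of elements near a given one, can be computed in time $\tilde O(1)$. We also require:

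* **(L1)** the code of a tuple determines the codes of its reordered subtuples;
* **(L2)** if $\bar a,\bar a'$ have equal codes and $\bar b$ is far from $\bar a\bar a'$, then $\bar a\bar b$ and $\bar a'\bar b$ have equal codes.

For tuples over $X_i$ of length at most $q-i$, define $\theta_i$ by letting $\theta_0$ be the code and
$$\theta_{i+1}(\bar a)=\big(\theta_i(\bar a),\ \{\theta_i(\bar ac):c\in X_i\}\big).$$
The *$i$-classes* partition $X_i$ according to $\theta_i$.

We define a relation *$i$-near* on $X_i$, with a bound $d_i=\tilde O(1)$ on the number of elements $i$-near a given one. For $i=0$ it is the given relation. Elements $x,y\in X_{i+1}$ are $(i+1)$-near if they are $i$-near elements $w,w'\in X_i$, respectively, where $w=w'$ or $w,w'$ share an $i$-class of size at most $qd_i$. We may take $d_{i+1}=qd_i^3$.

**Lemma 7.1.** *Let $\bar a,\bar a',\bar b$ be tuples over $X_i$ with $|\bar a\bar b|\le q-i$. If $\theta_i(\bar a)=\theta_i(\bar a')$ and $\bar b$ is $i$-far from $\bar a\bar a'$, then $\theta_i(\bar a\bar b)=\theta_i(\bar a'\bar b)$.*

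*Proof.* The case $i=0$ is (L2). Assume the lemma for $i$ and its hypotheses for $i+1$. The first coordinates of $\theta_{i+1}$ agree by induction. By symmetry, it remains to find for each $c\in X_i$ an answer $c'$ with $\theta_i(\bar a\bar bc)=\theta_i(\bar a'\bar bc')$.

If $c$ is $i$-far from $\bar a\bar a'$, then $c$ itself is an answer, by induction. Otherwise $c$ is $i$-far from $\bar b$. Choose $c'$ with $\theta_i(\bar ac)=\theta_i(\bar a'c')$. If $c'$ is $i$-far from $\bar b$, it is an answer, again by induction.

Suppose $c'$ is $i$-near $\bar b$. Since $\bar b$ is $(i+1)$-far from $\bar a\bar a'$, the element $c'$ is $i$-far from $\bar a'$, and the common $i$-class of $c$ and $c'$ has more than $qd_i$ members. Pick a member $c''$ that is $i$-far from $\bar a'\bar b$. Induction, applied to $c',c''$ and the far tuple $\bar a'$, gives $\theta_i(\bar a'c')=\theta_i(\bar a'c'')$. So $c''$ is an answer by the previous case. ∎

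Two local systems *agree outside $Z$* if elements outside $Z$ belong to the same sets $X_i$ in both, and tuples avoiding $Z$ have the same codes in both.

**Lemma 7.2.** *Suppose a local system is replaced by one that agrees with it outside a given set $Z$, and both systems can be accessed. Then the $i$-classes, for all $i\le m$, can be updated in time $\tilde O(|Z|)$.*

*Proof.* **Comparing types.** Order the values of $\theta_0$ lexicographically. Order the values of $\theta_{i+1}$ by their first coordinates. In case of a tie, put first the value whose set contains the least element of the symmetric difference. This is a linear order.

We show by induction that two tuples can be compared by $\theta_{i+1}$ in time $\tilde O(1)$, given the classes of ranks at most $i$. Assume $\theta_i(\bar a)=\theta_i(\bar a')$. Call $c\in X_i$ *unmatched* for $(\bar a,\bar a')$ if no $c'$ satisfies $\theta_i(\bar ac)=\theta_i(\bar a'c')$.

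By Lemma 7.1, an unmatched element is $i$-near $\bar a\bar a'$. To test such an element $c$, it suffices to try all $c'$ that are $i$-near $\bar a'$, and one member of the class of $c$ that is $i$-far from $\bar a'$, if there is one. Indeed, all far members give the same value, by Lemma 7.1. The unmatched elements for $(\bar a,\bar a')$ and for $(\bar a',\bar a)$ describe the symmetric difference. We find its least element by comparisons at rank $i$.

**Locality of changes.** Put $Z_0=Z$. Obtain $Z_i^+$ from $Z_i$ by adding every old or new $i$-class that meets $Z_i$ and has at most $qd_i$ members outside $Z_i$. Obtain $Z_{i+1}$ from $Z_i^+$ by adding all elements $i$-near it in either system. All these sets have size $\tilde O(|Z|)$.

We claim that tuples avoiding $Z_i$ compare by $\theta_i$ in the same way in both systems. This is clear for $i=0$. Let $\bar a,\bar a'$ avoid $Z_{i+1}$. By induction we may assume that they have equal $\theta_i$ in both systems. No element of $Z_i^+$ is unmatched in either system, since it is $i$-far from $\bar a\bar a'$.

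Now let $c\notin Z_i^+$ be matched by $c'$ in one system. If $c'\in Z_i$, then $c'$ is $i$-far from $\bar a'$, and its class has more than $qd_i$ members outside $Z_i$. By Lemma 7.1 we can replace $c'$ by such a member that is $i$-far from $\bar a'$. So we may assume $c'\notin Z_i$, and then $c'$ matches $c$ in the other system too.

Hence both systems have the same unmatched elements, and these lie outside $Z_i$. The claim follows by induction.

**The update.** Keep the $i$-classes in a balanced search tree ordered by $\theta_i$. For $i=0,\dots,m$ in turn, remove the elements of $Z_i$ from their classes and discard empty classes. By the claim, what remains is correct for the new system. Then insert the elements of $Z_i\cap X_i$ using comparisons. To compute $Z_{i+1}$ we also need the old classes. We read them from a second copy of the structure, on which the changes are replayed afterwards. ∎

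### 7.2 An unbreakable cell is a local system

Let $B_q\subseteq\dots\subseteq B_0=W$ be a chain, let $A\subseteq B_{m+1}$, and suppose $(W,A)$ is unbreakable. For a component $C$ of $\Gamma$ with a real vertex, put $X_i=C\cap B_i$.

**Pockets.** A *pocket* is a connected vertex set of $\Gamma$ of volume less than $s$ that has at most $q$ neighbors in $\Gamma$, all real. The pockets containing a given vertex can be listed in time $\tilde O(1)$ by the usual branching. Each undecided neighbor is either included or declared a boundary vertex. The depth is at most $s+q$, and the second choice is made at most $q$ times.

The *territory* of a real vertex $x\in C$ consists of:

* $x$, its real neighbors in $\Gamma$, and all sets $P\cup N_\Gamma(P)$ containing $x$, where $P$ is a pocket;
* every terminal that has a neighbor among these vertices and has at most $\beta$ neighbors in the component $C$.

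Territories have size $\tilde O(1)$. Each vertex or terminal lies in $\tilde O(1)$ territories within $C$, and these can be listed in time $\tilde O(1)$. Two real vertices are *near* if their territories intersect.

**Codes.** Let $\bar x$ be a nonempty tuple of at most $q$ real vertices of $C$. *Its pockets* are the components of $C-\bar x$ of volume less than $s$. There are at most $q\Delta$ of them. Together with $\bar x$, they have at most $\beta$ vertices and volume at most $\beta$. The *rest* is what remains of $C$. A terminal of $N(C)$ is *lost* if it has no neighbor in the rest, so at most $\beta$ terminals are lost.

The *basic code* of $\bar x$ lists:

* items 1 and 2 of its atomic type;
* the set of neighborhoods in $H(W)$ of its pockets;
* the entries with a neighbor in the rest;
* the lost terminals.

The *code* of $\bar x$ lists the basic codes of all its nonempty subtuples.

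**Lemma 7.3.** *This is a local system. Within $C$, the code determines $\mathrm{tp}^0_C$. If $C$ is wide, then $\mathrm{tp}^0_C$ also determines the code.*

*Proof.* Condition (L1) is immediate. Let $\bar a,\bar b$ be far. Then no entry or pocket of one meets, or is adjacent to, an entry of the other. So the pockets of $\bar a\bar b$ are those of $\bar a$ together with those of $\bar b$, and the same entries have a neighbor in the rest.

A terminal lost for $\bar a\bar b$ has at most $\beta$ neighbors in $C$. It cannot have neighbors on both the $\bar a$ side and the $\bar b$ side, as it would then lie in territories of both. So it is lost for $\bar a$ or for $\bar b$. Thus the codes of $\bar a$ and $\bar b$ determine that of $\bar a\bar b$, which gives (L2).

The components of $C-\bar x$ in the view and in $G$ have the same set of neighborhoods. The only difference is that an isolated block may represent several components. The rest is nonempty exactly when some entry is adjacent to it. By (U2) it is then a single component, whose neighbors are the listed entries and the terminals that are not lost. So the code determines $\mathrm{tp}^0_C$.

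If $C$ is wide, the rest has more than $\beta$ terminal neighbors, and each pocket has fewer. So its neighborhood can be recognized in $\mathrm{tp}^0_C$, and the code can be recovered. ∎

### 7.3 Finding a missing representative

**Lemma 7.4.** *Consider a phase for $(W,A)$ on a $t$-free graph, where $\omega\ge t$. Let $B_q\subseteq\dots\subseteq B_0=W$ and $R$ be growing sets with $A\subseteq B_{m+1}$ and $A\subseteq R\subseteq B_m$. There is a data structure with total time $\tilde O(M)$, plus $\tilde O(1)$ per call, that may be called whenever the chain is complete and $(W,A)$ is unbreakable. It either certifies that $R$ meets every class of $\sim^m_A$, or returns a vertex of $B_m$ in a class missed by $R$.*

*Proof.* By completeness and Lemma 4.2, $B_m$ meets every class of $\sim^m_A$. So it suffices to maintain the restriction of $\sim^m_A$ to $B_m-A$.

**Updating the local systems.** For each record we keep the local system from the previous call, which is empty for a new record. We log the changes between calls. A vertex is *dirty* if it entered or left the record, or if there was a change in its neighborhood, in the terminal status of a neighbor, or in its membership in some $B_i$. A terminal is dirty if its list in the record changed.

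Let $Z$ consist of the real vertices whose old or new territory contains something dirty. A tuple avoiding $Z$ has the same incident edges, pockets and lost terminals in both systems. So the systems agree outside $Z$, and we apply Lemma 7.2. By Lemmas 5.1 and 5.2, the sets $Z$ have total size $\tilde O(M)$ over the phase.

**Wide cells.** By Lemma 7.3, two vertices of a wide cell $C$ have equal $\theta_m$ exactly when they have equal restricted types. By Lemma 4.3, these are their true types $\mathrm{tp}^m_C$. So the $m$-classes are the classes we need.

**Narrow cells.** In a narrow cell $C$, the value $\theta_i$ determines the restricted type but may be finer. We claim that there are only $\tilde O(1)$ $i$-classes.

This is clear if $C$ has at most $2\beta$ real vertices. Otherwise let $\bar o$ list $2\beta+1$ of them. For every $\bar x$, the rest is the component containing a majority of $\bar o$. So $\mathrm{tp}^0_C(\bar o\bar x)$ determines the code of $\bar x$. If we add $X_0,\dots,X_m$ as colors, then $\mathrm{tp}^i_C(\bar ou)$ determines $\theta_i(u)$. Now apply Theorem 4.5 and Lemma 4.1 to $G[C\cup N(C)]$, with terminals $N(C)\cup\bar o$. They give $O(\omega+\beta)$ classes, as claimed.

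By Lemma 7.1, in the recursion defining the restricted type of a tuple it suffices to try the elements $i$-near it and one $i$-far member of each $i$-class that has one. So for $u\in X_m$ we can write out $\mathrm{tp}^m_C(u)$ as a sorted nested list in time $\tilde O(1)$. Whenever a narrow cell has changed, we do this for one member of each $m$-class. A dictionary keyed by these lists groups the $m$-classes of all narrow cells into the classes of $\sim^m_A$.

Finally, we count the members of $R$ in each class and keep a list of the classes with count zero. ∎

## 8 The data structure: proof of Theorem 1.1

### 8.1 Levels

There are levels $0,\dots,L$. Level $j$ stores a chain $A^j_q\subseteq\dots\subseteq A^j_0$ and the view $H^j=H(A^j_0)$. We keep $A^j_m\subseteq A^{j+1}_m$ for all $j<L$ and all $m$. At level $L$ all sets equal $V$, so $H^L=G$ and the chain is complete.

For $j<L$, divide the operations into consecutive *phases of level $j$*, each of length $2^j$. With $W=A^{j+1}_0$, level $j$ runs:

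* the structure of Lemma 5.2 for each $A=A^j_m$, which in particular maintains $H^j$;
* a *cut detector* from Lemma 6.1 for each $A=A^j_{m+1}$, where $m<q$;
* a *type structure* from Lemma 7.4 for each $m<q$, with $A=A^j_{m+1}$, $R=A^j_m$ and the chain of level $j+1$.

To *pin* a vertex at level $j$ is to add it to all sets of all levels $i\ge j$, from the top down. Requests are pinned in this way because Lemma 7.4 needs $A^j_{m+1}\subseteq A^{j+1}_{m+1}$.

### 8.2 Implementation of operations

An update or a query is processed as follows.

1. For each level whose phase begins now, from the top down, empty its sets and build its structures from the view above it.
2. Pin at level $0$ the at most $q$ vertices named by the operation. If it is an update, apply it to $G$ and to all views.
3. Inspect the levels $j=L-1,\dots,0$ in turn. Call the cut detectors of level $j$. If one returns a request, pin it at level $j$ and restart Step 3. Otherwise call the type structures. If the one with index $m$ returns a vertex, add it to $A^j_m,\dots,A^j_0$ and restart Step 3.

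All required inclusions are preserved. Phases of different levels are nested, and updates affect only pinned vertices. So each phase of level $j$ is a phase in the sense of Section 5. A type structure is called only when its pair is unbreakable and the chain above it is complete. Each restart enlarges a set, so Step 3 ends. At that point all chains are complete.

For a query $\bar a$, let $r\le q$ be the quantifier rank of $\exists\bar y\,\varphi$. We evaluate $\exists\bar y\,\varphi(\bar a,\bar y)$ by brute force, with quantifiers at depth $i$ ranging over $A^0_{r-i}$. Atoms on real vertices are evaluated in $H^0$. Since $\bar a$ is pinned, Lemma 4.3 with $U=V$ shows that the answer is correct. Applied to $\bar a\bar b$, it also shows that a witness $\bar b$ found in this way is a witness in $G$.

The assumptions that $G$ is $t$-free and $\omega\ge t$ enter the preceding lemmas only through bounds on size and time. So the answers are correct on all graphs.

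### 8.3 Running time

Assume that $G$ is always $t$-free. We may assume that $n$ is large in terms of $\varphi$ and $t$, since otherwise each operation takes bounded time. In particular $\omega\ge t$.

**Lemma 8.1.** *At all times, $H^j$ has size $O(|A^j_q|+1)$.*

*Proof.* The members of $A^j_m$ are pairwise inequivalent under $\sim^m_{A^j_{m+1}}$. Indeed, a vertex enters $A^j_m$ either as a terminal or as the first member of its class. Adding terminals only refines the equivalence, by Lemma 4.2, and updates do not change it. So Theorem 4.5 gives $|A^j_m|=O(|A^j_{m+1}|+1)$. Apply this $q$ times, and then use Lemma 4.4. ∎

**Lemma 8.2.** *At all times, $|A^j_q|\le2q\cdot2^j$.*

*Proof.* This holds for $j=L$, since $n\le2^L$. Consider the first pinning step that violates the bound, say at level $j$. Until then, Lemma 8.1 shows that in every phase of every level $i<L$ we have $M\le c_22^i$, for a constant $c_2$ independent of $i$.

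The operations in the current phase of level $j$ name at most $q2^j$ vertices. Every other member of $A^j_q$ was requested during this phase at some level $i\le j$. Level $i$ has had at most $2^{j-i}$ phases in this time, each with $q$ detectors. Lemma 6.1 covers all these requests, including one being pinned now. So
$$|A^j_q|\le q2^j+\sum_{i\le j}2^{j-i}\cdot q\cdot\frac{6c_22^i}{\Delta}\le q2^j\Big(1+\frac{6c_2}{L}\Big).$$
For $L\ge6c_2$ this is at most $2q\cdot2^j$, a contradiction. ∎

Thus $M=O(2^j)$ in every phase of level $j$. By Lemmas 5.2, 6.1 and 7.4, the phase costs $\tilde O(2^j)$, apart from the cost per call. Level $j$ causes $O(2^j)$ restarts per phase, because each of them enlarges one of its sets. Each restart and each operation leads to $O(L)$ calls. The view $H^0$ has bounded size, so evaluating a query takes constant time.

A sequence of $p$ operations meets at most $p/2^j+1$ phases of level $j$. The total time is therefore
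$$\tilde O(n)+\sum_{j<L}\Big(\frac p{2^j}+1\Big)\cdot\tilde O(2^j)=\tilde O(n+p).$$
This proves Theorem 1.1. ∎

## 9 Enumeration and edge failures

*Proof of Theorem 1.2.* Let $\bar y=y_1\dots y_\ell$, and add colors $P_1,\dots,P_\ell$. For each $i$, apply Theorem 1.1 to
$$\neg P_i(y_i)\wedge\exists y_{i+1}\dots\exists y_\ell\ \varphi(\bar x,\bar y),$$
with input $\bar xy_1\dots y_{i-1}$ and output $y_i$.

List the answers by depth-first search. At depth $i$, ask for a value of $y_i$, color it $P_i$, recurse, and repeat. When no value remains, remove the colors $P_i$ that were placed. Every value found extends to an answer, so the search uses $O(N+1)$ operations. ∎

*Proof of Theorem 1.3.* Replace each vertex $v$ by a path consisting of a node that represents $v$ and one port for each incident edge. Replace each edge by a node adjacent to its two ports. Mark the three kinds of nodes by colors.

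The resulting graph has maximum degree at most $3$, so it is $5$-free. Edge failures become vertex failures, and the formula translates into separator logic by restricting its quantifiers to the appropriate colors. An update changes $O(1)$ edges and colors. We keep spare isolated nodes, and rebuild with twice as many nodes when they run out. Now apply Theorem 1.1. ∎

## 10 Discussion

Our bounds are amortized, and the exponent of $\log n$ grows with the formula. It is natural to ask for worst-case bounds and for an absolute exponent. We also make no claim that the constant factor is computable from $\varphi$ and $t$, because the proof of Theorem 4.5 uses smallest models. The algorithm itself does not use this constant.

A further question is whether Theorem 1.1 extends to the disjoint-paths logic of [SSSTV24]. Our types record only how a few failures partition the neighbors of a cell. A system of disjoint paths may cross one cell arbitrarily often, so that logic would need different types and different views.
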